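\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cH{\mathcal{H}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\cD{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\cS{\mathcal{S}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\HS{\mathrm{HS}}
\def\op{\mathrm{op}}
\def\les{\lesssim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[KP-I at the scaling exponent]
{Low regularity solutions for a 2D resonant quadratic equation:
KP-I at the scaling exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the KP-I equation
$$u_t+u_{xxx}-3\partial_x^{-1}u_{yy}=6uu_x,\qquad u:\R\times\R^2\to\R,$$
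is globally well-posed, with scattering, for small data in the scale
invariant space $\dot H^{-1/2,0}(\R^2)$. We also prove global
well-posedness for data of any size in $\dot H^{-1/2,0}\cap L^2$.
Earlier work gave local well-posedness in $H^{s,0}$ for $s>1/2$, global
well-posedness in the energy space, and scattering for small data in
weighted spaces.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether a quadratic dispersive equation in two space
dimensions can be solved at its scaling exponent when it has three-wave
resonances, that is, when two free waves can combine into a third.

For the model $iu_t-\Delta u=u^2$ on $\R^2$, Bejenaru and De Silva
\cite{BD}, building on \cite{BT}, obtained local well-posedness in $H^s$
for every $s$ above the scaling exponent $-1$. They left the scaling
exponent itself open in dimensions two and three. They also noted that the
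resonance inequality, on which the one-dimensional theory rests, fails in
these dimensions. The following has been learned since.

\begin{itemize}
\item The equation of \cite{BD} is ill-posed in $H^{-1}(\R^2)$, see
\cite{IO}.
\item In three dimensions the trilinear restriction estimate holds below
$L^1$, see \cite{Be}. Bejenaru, Borges and Chan \cite{BBC} have developed a
transference theory for the trilinear estimate and applied it to the
quadratic Schr\"odinger equation. In two dimensions there is no such room,
because $L^1$ is the endpoint, see \cite{BCT}.
\item In two dimensions the scaling exponent has been reached for equations
that satisfy a resonance inequality. The model result is the theorem of
Hadac, Herr and Koch \cite{HHK} for KP-II in $\dot H^{-1/2,0}$.
\end{itemize}

We treat the resonant counterpart of KP-II, which is the KP-I equation
\begin{equation}\label{KP}
\begin{cases}
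u_t=\cL u+3\partial_x(u^2),\qquad
\cL:=-\partial_x^3+3\partial_x^{-1}\partial_y^2,\\
u(0,x,y)=u_0(x,y)\in\R .
\end{cases}
\end{equation}
The symbol of $\cL$ is $i\omega$, where
$\omega(\xi,\eta)=\xi^3+3\eta^2/\xi$. The scaling
$u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ preserves both
\eqref{KP} and the norm
\begin{equation}\label{norm}
\|u\|^2:=\iint\frac{|\hat u(\xi,\eta)|^2}{2|\xi|}\,d\xi\,d\eta .
\end{equation}
We write $\cH=\dot H^{-1/2,0}(\R^2)$ for the corresponding Hilbert space of
real distributions. Thus the scaling exponent in the scale
$H^{s,0}=L^2_yH^s_x$ is $s_c=-1/2$. The best results for \eqref{KP} that we
are aware of are far from it:

\begin{itemize}
\item local well-posedness in $H^{s,0}$ for $s>1/2$, see \cite{Gu} and the
earlier \cite{GPW,GM};
\item global well-posedness in the energy space
$\{u,\,u_x,\,\partial_x^{-1}u_y\in L^2\}$, due to Ionescu, Kenig and Tataru
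\cite{IKT}, after \cite{MST2,Ke};
\item for small data in weighted spaces, a local theory by iteration
\cite{CIKS}, and decay and scattering \cite{HN,HIT}.
\end{itemize}

We take the existence of regular solutions from the literature. Let
$\mathbb E^2$ be the space of real $u$ with
$(1+|\xi|+|\eta/\xi|)^2\hat u\in L^2$. For every $u_0\in\mathbb E^2$,
problem \eqref{KP} has a unique solution $u\in C(\R;\mathbb E^2)$, and its
$L^2$ norm is conserved; see \cite{Ke} and \cite[Theorem 1.1]{IKT}. Set
$$\cY:=\cH\cap L^2,\qquad \|u\|_{\cY}:=\|u\|+\|u\|_{L^2},\qquad
\cZ:=\cH\cap\mathbb E^2 .$$
The space $\cZ$ is dense in $\cH$ and in $\cY$. We call the solutions with
data in $\cZ$ \emph{regular}. Our results are the following.

\begin{thm}\label{small}
There is $\delta>0$ such that the following holds on the ball
$B=\{u_0\in\cH:\|u_0\|<\delta\}$.

{\rm(a)} The solution map on $B\cap\cZ$ extends to a real analytic map
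$B\to C_b(\R;\cH)$, and any two of these solutions satisfy
$$\sup_{t\in\R}\|u(t)-v(t)\|\le3\|u_0-v_0\| .$$

{\rm(b)} For every $u_0\in B$ there are $f_\pm\in\cH$ with
$$\lim_{t\to\pm\infty}\|u(t)-e^{t\cL}f_\pm\|=0 .$$
The maps $u_0\mapsto f_\pm$ are bi-Lipschitz onto neighborhoods of $0$. If
in addition $u_0\in L^2$, then the convergence also holds in $L^2$.

{\rm(c)} There is a real analytic diffeomorphism $\cF$ between
neighborhoods of $0$ in $\cH$ such that $\cF(u(t))=e^{t\cL}\cF(u_0)$ for
all $u_0\in B$ and $t\in\R$.
\end{thm}

\begin{thm}\label{large}
The solution map on $\cZ$ extends to a map $\cY\to C(\R;\cY)$. For every
$T$, it is Lipschitz from bounded subsets of $\cY$ to $C([-T,T];\cY)$. The
resulting solutions satisfy the Duhamel form of \eqref{KP}, conserve the
$L^2$ norm, and obey
\begin{equation}\label{growth}
\|u(t)\|\le\|u_0\|+\|u_0\|_{L^2}+C|t|^{3/4}\|u_0\|_{L^2}^2 .
\end{equation}
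\end{thm}

Neither theorem assumes a spatial weight or any regularity in $y$. The
smallness in Theorem \ref{small}(b) is necessary, since the lump solution
$-2\partial_x^2\log((x-3t)^2+y^2+1)$ belongs to $\cH$ and does not scatter.
The flow of KP-I fails to be $C^2$ in the inhomogeneous anisotropic Sobolev
spaces \cite{MST1}, and it fails to be uniformly continuous in the energy
space \cite{KT}. Our results are compatible with these, because
\eqref{norm} penalizes low $x$-frequencies.

We also say what is not proved here. We do not remove the low frequency
condition from Theorem \ref{large}. That theorem therefore does not cover
all of $L^2$, nor all of the energy space. We do not treat large data in
$\cH$. Finally, the proofs use the Lax pair of \eqref{KP}, so they do not
apply to quadratic Schr\"odinger equations.

Instead of iterating the Duhamel formula, we construct the scattering
operator of the one-dimensional Schr\"odinger equation
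$i\psi_y=-\psi_{xx}+u\psi$, in which $y$ plays the role of time, for every
potential $u\in\cH$. The core is a bilinear estimate, Lemma \ref{bil}. It
rests on the following observation: when three Fourier modes of the
potential interact, one of their three times is a convex combination of the
other two. A related convexity argument recovers the high frequencies of a
large potential from its scattering operator. The low frequencies are then
controlled by the equation itself.

Several ingredients are borrowed. The Lax pair is Dryuma's \cite{Dr}.
Inverse scattering for KP-I with smooth decaying data was developed in
\cite{Ma,FA,Zh}. Scattering maps on a critical space were obtained for the
Davey--Stewartson II equation in \cite{Br,NRT}. The isometry \eqref{iso}
below is dual to a bilinear identity of Ozawa and Tsutsumi \cite{OT}, and
Schatten class bounds for wave operators with potentials in Lebesgue spaces
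appear in \cite{FLLS}. The bisection of the time axis is that of Christ and
Kiselev \cite{CK}. The passage from the second to all higher iterated
integrals is a form of Lyons' extension theorem \cite{Ly}.

Section 2 describes the scattering map, lists the four properties that we
need, and deduces both theorems from them. These properties are proved in
Sections 3 to 6.

\section{Description of the scattering map}

We write $A\les B$ if $A\le CB$ with an absolute constant. Other
dependencies are shown by subscripts. The unitary Fourier transform on
$\R^2$ is $\hat u$, and the partial transform $\tilde u$ is defined by
$u(x,y)=\int e^{ix\xi}\tilde u(\xi,y)\,d\xi$. We denote by $P_{\le N}$ and
$P_{>N}$ the sharp cutoffs to $|\xi|\le N$ and $|\xi|>N$. For an interval
$I$, the product of $u$ with the indicator of $\{y\in I\}$ is written
$u1_I$. Let $\cH_\C$ be the complexification of $\cH$. The norm
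\eqref{norm} is local in $y$:
$$\|u1_I\|^2=\int_Im_u(y)\,dy,\qquad
m_u(y):=\pi\int|\tilde u(\xi,y)|^2\,\frac{d\xi}{|\xi|}.$$
With $\tau_hu(x,y)=u(x+h,y)$ and $\Delta_h=\tau_h-1$, Plancherel's theorem
gives
\begin{equation}\label{diff}
\int_\R\|\Delta_hu\|^2\,\frac{dh}{h^2}=\pi\|u\|_{L^2}^2 .
\end{equation}

We use two dense classes. The class $\cD\subset\cH_\C$ consists of those
$u$ for which $\tilde u$ is measurable, compactly supported and $O(|\xi|)$.
It is stable under cutoffs in $y$ and in $\xi$. The class
$\cD^\infty\subset\cZ$ consists of the real $u$ with
$\hat u\in C_c^\infty(\{\xi\ne0\})$. It is stable under $e^{t\cL}$.

Let $D=-i\partial_x$, and let $\HS$ be the space of Hilbert--Schmidt
operators on $L^2(\R_x)$. For $u,u_1,\dots,u_n\in\cD$ define
\begin{gather*}
V_u(y):=e^{iyD^2}u(\cdot,y)e^{-iyD^2},\\
T_n(u_1,\dots,u_n):=\int_{y_1>\dots>y_n}V_{u_1}(y_1)\cdots V_{u_n}(y_n)\,
dy_1\cdots dy_n .
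\end{gather*}
Note that $\int\|V_u(y)\|_{\op}\,dy=\|u\|_{L^1_yL^\infty_x}<\infty$. Let
$\Psi_u(y,y')$ be the propagator of $i\partial_y\Psi=V_u(y)\Psi$. The
\emph{scattering operator} of $u$ is
\begin{equation}\label{dyson}
\cS(u):=\Psi_u(\infty,-\infty)=1+\sum_{n\ge1}(-i)^nT_n(u,\dots,u).
\end{equation}
It is unitary when $u$ is real, and $\Psi_u(y,y')=\cS(u1_{(y',y)})$ for
$y'<y$. Applying $\tau_h$ to all the arguments of $T_n$ conjugates $T_n$ by
$e^{ihD}$.

In the Fourier representation of $L^2(\R_x)$, the operator $T_1u$ has the
kernel $\hat u(k-l,l^2-k^2)$. Under the change of variables
$(\xi,\eta)=(k-l,l^2-k^2)$ we have $d\xi\,d\eta=2|\xi|\,dk\,dl$ and
$\omega=4(k^3-l^3)$. Therefore
\begin{equation}\label{iso}
\|T_1u\|_{\HS}=\|u\|,\qquad
T_1(e^{t\cL}u)=e^{4itD^3}(T_1u)e^{-4itD^3}.
\end{equation}
So $T_1$ extends to a unitary map from $\cH_\C$ onto $\HS$, and it takes
$\cH$ onto the self-adjoint operators in $\HS$. We use it to regard the
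scattering operator as a function on $\R^2$, by setting
$$\sigma(u):=iT_1^{-1}(\cS(u)-1),\qquad
\sigma_t(f):=e^{-t\cL}\sigma(e^{t\cL}f).$$
These definitions are justified by the first part of the next Proposition.

\begin{prop}\label{main}
The following four properties hold.

\smallskip\noindent$\bullet$ {\rm Multilinear estimate:} There are
constants $c_n$, with $\sum c_nr^n<\infty$ for every $r>0$, such that
\begin{equation}\label{multi}
\|T_n(u_1,\dots,u_n)\|_{\HS}\le c_n\Big(\int_\R m\,dy\Big)^{n/2}
\end{equation}
whenever $u_j\in\cD$ and $m_{u_j}\le m$ for all $j$. Consequently $\sigma$
extends to an entire map $\cH_\C\to\cH_\C$, with
$\sigma(u)=u+O(\|u\|^2)$ near $0$. This map and its derivatives are bounded
on bounded sets.

\smallskip\noindent$\bullet$ {\rm Linearization:} Every regular solution
lies in $C(\R;\cZ)$ and satisfies
\begin{equation}\label{lin}
\sigma(u(t))=e^{t\cL}\sigma(u_0).
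\end{equation}

\smallskip\noindent$\bullet$ {\rm Asymptotics:} For every $f\in\cH$,
\begin{equation}\label{lim}
\lim_{t\to\pm\infty}\sigma_t(f)\quad\text{exists in }\cH_\C .
\end{equation}

\smallskip\noindent$\bullet$ {\rm High frequency stability:} For every $R$
there is $N=N(R)$ such that, if $u,v\in\cY$ have norm at most $R$, then
\begin{equation}\label{stab}
\|u-v\|_{\cY}\les_R\|\sigma(u)-\sigma(v)\|_{\cY}+\|P_{\le N}(u-v)\|
\les_R\|u-v\|_{\cY}.
\end{equation}
\end{prop}

The rest of this section derives the two theorems from Proposition
\ref{main}.

\begin{proof}[Proof of Theorem \ref{small}]
For small $u\in\cH_\C$ set
$$\cF(u):=T_1^{-1}\big(i\log\cS(u)\big),$$
where the logarithm is defined by its power series in the Banach algebra
$\HS$. This map is holomorphic, commutes with $\tau_h$, and satisfies
$\cF(u)=u+O(\|u\|^2)$. It takes real elements to real elements, because
$\cS(u)$ is unitary for $u\in\cH$ by continuity. Fix $r>0$ so that
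$\|d\cF-1\|\le1/2$ on the ball $\|u\|\le r$. On this ball
\begin{equation}\label{bilip}
\tfrac12\|u-v\|\le\|\cF(u)-\cF(v)\|\le\tfrac32\|u-v\| .
\end{equation}
By the contraction principle, $\cF$ has a holomorphic inverse $\cG$ on the
ball of radius $r/2$. It is bounded by $r$ and also preserves real
elements. Put $\delta=r/4$.

Let $u$ be a regular solution with $u_0\in B$. By \eqref{lin} and
\eqref{iso}, $\cS(u(t))=e^{4itD^3}\cS(u_0)e^{-4itD^3}$. Hence
$\cF(u(t))=e^{t\cL}\cF(u_0)$ as long as $\|u(t)\|\le r$, and then
\eqref{bilip} gives $\|u(t)\|\le3r/4$. By continuity this holds for all
$t$, so
$$u(t)=\cG\big(e^{t\cL}\cF(u_0)\big).$$
The right side is defined for every $u_0\in B$. It is a bounded holomorphic
function of $u_0$, uniformly in $t$, and it is $3$-Lipschitz by
\eqref{bilip}. This proves (a) and (c).

For (b), set $\cF_t=e^{-t\cL}\cF e^{t\cL}$ and $f(t)=e^{-t\cL}u(t)$, so
that $\cF_t(f(t))=\cF(u_0)$. By \eqref{iso},
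$$\cF_t(f)=T_1^{-1}\big(i\log(1-iT_1\sigma_t(f))\big).$$
So \eqref{lim} shows that $\cF_t$ has pointwise limits $\cF_\pm$ on the
real ball $\|f\|\le r$. The maps $\cF_t-1$ and $\cF_\pm-1$ are
$\frac12$-Lipschitz and vanish at $0$. Hence there is a unique $f_\pm$ in
this ball with $\cF_\pm(f_\pm)=\cF(u_0)$, and
$$\|f(t)-f_\pm\|\le2\|\cF_t(f(t))-\cF_t(f_\pm)\|
=2\|\cF_\pm(f_\pm)-\cF_t(f_\pm)\|\to0 .$$
The map $u_0\mapsto f_\pm$ is bi-Lipschitz. Its image contains every $f$
with $\|f\|<\delta/3$, as one sees by taking $u_0=\cG(\cF_\pm(f))$.

Finally, (a) applied to $u_0$ and $\tau_hu_0$ gives
$\|\Delta_hf(t)\|\le3\|\Delta_hu_0\|$. If $u_0\in L^2$, then \eqref{diff}
and dominated convergence show that $f(t)\to f_\pm$ in $L^2$.
\end{proof}

For large data we need an elementary bound on the low frequencies.

\begin{lem}\label{low}
If $F\in C([0,t];L^1\cap L^2(\R^2))$, then
$$\Big\|\int_0^te^{-s\cL}P_{\le N}\partial_xF(s)\,ds\Big\|
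\les N^{5/4}\|F\|_{L^{4/3}([0,t];L^1)} .$$
\end{lem}

\begin{proof}
For fixed $\xi$, the group $e^{s\cL}$ acts in $y$ as a unimodular factor
times a Schr\"odinger group. Its $L^1_y\to L^\infty_y$ norm is
$\les|\xi/s|^{1/2}$. Moreover
$\|\tilde F(s,\xi,\cdot)\|_{L^1_y}\les\|F(s)\|_{L^1}$. Expanding the
square, we bound the square of the left side by a constant times
$$\int_{|\xi|\le N}|\xi|^{3/2}\,d\xi\int_0^t\!\!\int_0^t
\frac{\|F(s)\|_{L^1}\|F(s')\|_{L^1}}{|s-s'|^{1/2}}\,ds\,ds' .$$
The Hardy--Littlewood--Sobolev inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
We consider $t\ge0$; negative times are treated in the same way. For a
regular solution we have $\|P_{>1}u(t)\|\le\|u_0\|_{L^2}$. Lemma \ref{low},
with $N=1$ and $F=u^2$, then gives \eqref{growth}.

Let $u,v$ be regular solutions with data in a fixed ball of $\cY$. By
\eqref{growth}, they remain in a fixed ball of some radius $R$ for
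$0\le t\le T$. Put $w=u-v$. By \eqref{lin}, the quantity
$\|\sigma(u(t))-\sigma(v(t))\|_{\cY}$ is constant. By the second inequality
in \eqref{stab}, it is $\les_R\|w(0)\|_{\cY}$. Now apply the first
inequality in \eqref{stab} at time $t$, and estimate $P_{\le N}w(t)$ by
Lemma \ref{low} with $F=(u+v)w$. This gives
$$\|w(t)\|_{\cY}^{4/3}\les_R\|w(0)\|_{\cY}^{4/3}
+\int_0^t\|w(s)\|_{L^2}^{4/3}\,ds .$$
Gronwall's inequality yields the Lipschitz bound, and the solution map
extends to $\cY$ by density. The conservation law and \eqref{growth} pass
to the limit. So does the Duhamel formula
$$\hat u(t)=e^{it\omega}\hat u_0
+3i\xi\int_0^te^{i(t-s)\omega}\,\widehat{u^2}(s)\,ds,$$
because the squares of the approximating solutions converge in
$C([0,T];L^1)$.
\end{proof}

\section{The proof of the estimate \eqref{multi}}

We first rewrite $T_n$ in phase space. We then prove the bilinear case,
from which all the others follow.

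\subsection{Interaction of three modes}

For $z=(\xi,s)\in\R^2$ let $W(z)=e^{i(\xi x+2sD)}$. For a bounded compactly
supported function $a$ let $\Op(a)=\int a(z)W(z)\,dz$. We use the standard
identities (see \cite[Chapter 1]{Fo})
\begin{equation}\label{weyl}
W(z)W(z')=e^{-iz\wedge z'}W(z+z'),\qquad
\|\Op(a)\|_{\HS}^2=\pi\|a\|_{L^2}^2,
\end{equation}
where $z\wedge z'=\xi s'-s\xi'$. By polarization,
$\tr(\Op(a)\Op(b))=\pi\int a(z)b(-z)\,dz$.

Since $e^{iyD^2}xe^{-iyD^2}=x+2yD$, we have
\begin{equation}\label{VW}
V_u(y)=\int\tilde u(\xi,y)\,W(\xi,y\xi)\,d\xi .
\end{equation}
We therefore call $y(z):=s/\xi$ the \emph{time} of $z$. For $u_j\in\cD$ set
$a_j(z)=\tilde u_j(\xi,y(z))/|\xi|$, which is bounded and compactly
supported. Then
$$T_n(u_1,\dots,u_n)=\int_{y(z_1)>\dots>y(z_n)}
a_1(z_1)\cdots a_n(z_n)\,W(z_1)\cdots W(z_n)\,dz_1\cdots dz_n .$$
By \eqref{weyl}, this equals $\Op(a)$ for a bounded compactly supported
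$a$. In particular it lies in $\HS$.

Given a non-negative $m\in L^1(\R)$, we define partitions $\cI_\ell$ of
$\R$ into half-open intervals as follows. We start from $\cI_0=\{\R\}$. To
obtain $\cI_{\ell+1}$, we cut each $I\in\cI_\ell$ into a left part $I_-$
and a right part $I_+$ on which $m$ has the same integral.

\begin{lem}\label{bil}
For $u_1,u_2\in\cD$ we have
$\|T_2(u_1,u_2)\|_{\HS}\les\|u_1\|\,\|u_2\|$.
\end{lem}

\begin{proof}
Since $T_1(\cD)$ is dense in $\HS$, it suffices to bound
$\tr(T_2(u_1,u_2)\,T_1u_3)$ for $u_1,u_2,u_3\in\cD$ of norm at most one.
Splitting each function into two, we may assume that $\xi$ has a fixed sign
wherever $\tilde u_j\neq0$.

Write $z_3=-z_1-z_2$ and $y_j=y(z_j)$. For $E\subset\R^3$ set
$$\Lambda(E):=\pi\iint1_E(y_1,y_2,y_3)\,a_1(z_1)a_2(z_2)a_3(z_3)\,
e^{-iz_1\wedge z_2}\,dz_1\,dz_2 .$$
The integral converges absolutely, and the quantity to be estimated is
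$\Lambda(\{y_1>y_2\})$. On a product of intervals, $\Lambda$ is the trace
of the product of the three operators $T_1(u_j1_{I_j})$. By \eqref{iso},
\begin{equation}\label{box}
|\Lambda(I_1\times I_2\times I_3)|\le
\|u_11_{I_1}\|\,\|u_21_{I_2}\|\,\|u_31_{I_3}\| .
\end{equation}

The relation $z_1+z_2+z_3=0$ says that
$$\xi_1+\xi_2+\xi_3=0,\qquad\xi_1y_1+\xi_2y_2+\xi_3y_3=0 .$$
If the three signs agree, then $\Lambda=0$. Otherwise let $p,q$ be the two
indices with the same sign, and let $r$ be the third. Then
$$y_r=\frac{\xi_py_p+\xi_qy_q}{\xi_p+\xi_q}$$
is a strict convex combination of $y_p$ and $y_q$. So, outside a null set,
the integrand vanishes unless $y_p<y_r<y_q$ or $y_q<y_r<y_p$. These two
orderings are the reverse of each other, so exactly one of them has
$y_1>y_2$. After exchanging $p$ and $q$ if necessary, we obtain
$$\Lambda(\{y_1>y_2\})=\Lambda(\{y_p<y_q\}).$$

Form the partitions $\cI_\ell$ for $m=m_{u_1}+m_{u_2}+m_{u_3}+m_0$, where
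$m_0$ is any positive function of integral one. Any two distinct points are
separated by some $\cI_\ell$. Hence $\{y_p<y_q\}$ is the disjoint union of
the sets $\{y_p\in I_-,\ y_q\in I_+\}$, over all $\ell\ge0$ and
$I\in\cI_\ell$. On such a set we also have $y_r\in I$, by convexity. All
three factors in \eqref{box} are therefore localized to $I$, and
$$|\Lambda(\{y_p<y_q\})|\le
\sum_{\ell\ge0}2^\ell\,(4\cdot2^{-\ell})^{3/2}\les1 .\qedhere$$
\end{proof}

\subsection{Higher orders}

\begin{proof}[Proof of \eqref{multi}]
Let $c_n\in[0,\infty]$ be the best constant in \eqref{multi}, and put
$c_0=1$. We have $c_1=1$ by \eqref{iso}, and $c_2<\infty$ by Lemma
\ref{bil}. By homogeneity we may assume $\int m=1$. Write $T_n^I$ for $T_n$
with all its arguments multiplied by $1_I$. Sorting the times between $I_+$
and $I_-$ gives
\begin{equation}\label{chen}
T_n^I=T_n^{I_+}+T_n^{I_-}
+\sum_{k=1}^{n-1}T_k^{I_+}(u_1,\dots,u_k)\,
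T_{n-k}^{I_-}(u_{k+1},\dots,u_n).
\end{equation}

\noindent\textbf{Step 1.} An exponential bound.

Let $n\ge3$, assume that $c_1,\dots,c_{n-1}$ are finite, and put
$b_n=\sum_{k=1}^{n-1}c_kc_{n-k}$. Iterating \eqref{chen} $L$ times, we get
$$\|T_n\|_{\HS}\le b_n\sum_{\ell=0}^{L-1}2^\ell\,2^{-(\ell+1)n/2}
+\sum_{I\in\cI_L}\|T_n^I\|_{\HS} .$$
The first sum is at most $(2^{n/2}-2)^{-1}\le2$. For the second we write
$$T_n^I=\int_IV_{u_1}(y)\,
T_{n-1}^{I\cap(-\infty,y)}(u_2,\dots,u_n)\,dy .$$
This bounds the second sum by
$c_{n-1}2^{-L(n-1)/2}\|u_1\|_{L^1_yL^\infty_x}$, which tends to zero as
$L\to\infty$. Thus $c_n\le Cb_n$ for all $n\ge2$, with $C=\max(2,c_2)$.
Comparison with the Catalan numbers gives $c_n\le(4C)^n$.

\smallskip
\noindent\textbf{Step 2.} Convergence for every radius.

A single use of \eqref{chen} gives
$c_n\le2^{-n/2}\sum_{k=0}^nc_kc_{n-k}$. So the function
$\Phi(r)=\sum_{n\ge0}c_nr^n$ satisfies $\Phi(r)\le\Phi(r/\sqrt2)^2$. It is
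finite for small $r$ by Step 1, and hence for all $r$.

Each $T_n$ now extends to a bounded multilinear map on $\cH_\C$, and the
series \eqref{dyson} converges in $\HS$ uniformly on bounded sets. The
assertions about the derivatives of $\sigma$ follow from Cauchy's
estimates.
\end{proof}

\section{The proof of the identity \eqref{lin}}

Put $Q(u)=3\partial_x(u^2)$. The weight defining $\mathbb E^2$ dominates
$1+\xi^2+|\eta|$, whose reciprocal is in $L^2(\R^2)$. Hence
$\mathbb E^2\subset L^\infty$, and
$$\|\partial_x(uv)\|\les\|uv\|_{H^{1,0}}
\les\|u\|_{\mathbb E^2}\|v\|_{\mathbb E^2}.$$
So $Q:\mathbb E^2\to\cH$ is continuous. By the Duhamel formula, regular
solutions lie in $C(\R;\cZ)$. The Lax pair enters through the following
lemma, which concerns a fixed time.

\begin{lem}\label{lax}
If $u\in\cD^\infty$, then $\sigma(u)$ belongs to the domain of the
skew-adjoint operator $\cL$ on $\cH_\C$, and
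\begin{equation}\label{inf}
\cL\sigma(u)=d\sigma(u)\big[\cL u+Q(u)\big].
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $u$ is real and
$\tilde u\in C_c^\infty((\R\setminus\{0\})\times(a,b))$. Then both $u$ and
$K:=\cL u+Q(u)$ belong to $\cD$. Set
$$H(y)=-\partial_x^2+u,\qquad
A(y)=-4\partial_x^3+6u\partial_x+3u_x+g,\qquad
g=-3i\partial_x^{-1}u_y .$$
A direct computation gives
\begin{align*}
[A,H]&=-u_{xxx}+6uu_x+2g_x\partial_x+g_{xx},\\
iA_y&=6iu_y\partial_x+3iu_{xy}+3\partial_x^{-1}u_{yy}.
\end{align*}
The sum $[A,H]+iA_y$ is therefore multiplication by $K$.

Let $U(y,y')=e^{-iyD^2}\Psi_u(y,y')e^{iy'D^2}$. This is the propagator of
$i\psi_y=H\psi$, and it preserves $H^\infty(\R)$. On that space,
$$\partial_y\big(U(b,y)A(y)U(y,a)\big)=-i\,U(b,y)K(\cdot,y)U(y,a).$$
Integrate over $(a,b)$, and use $A(a)=A(b)=4iD^3$. We find
$$[4iD^3,\cS(u)]=-i\int_a^b\Psi_u(b,y)V_K(y)\Psi_u(y,a)\,dy
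=d\cS(u)[K].$$
So the kernel of $d\cS(u)[K]\in\HS$ equals $4i(k^3-l^3)$ times the kernel
of $\cS(u)-1$. This is \eqref{inf}.

Now let $u\in\cD^\infty$. Apply the above to $u_L=\chi(y/L)u$, where
$\chi\in C_c^\infty(\R)$ is real and equals one near $0$. Then $u_L\to u$
in the Schwartz topology, with a fixed $\xi$-support. Hence $u_L$,
$\cL u_L$ and $Q(u_L)$ converge in $\cH$. Since $\cL$ is closed,
\eqref{inf} holds for $u$.
\end{proof}

\begin{proof}[Proof of \eqref{lin}]
For $f\in\cD^\infty$, Lemma \ref{lax} gives
\begin{equation}\label{dt}
\partial_t\sigma_t(f)=-e^{-t\cL}\,
d\sigma(e^{t\cL}f)\big[Q(e^{t\cL}f)\big].
\end{equation}
The right side is continuous from $\R\times\cZ$ to $\cH_\C$. Integrating in
$t$ and using density, we obtain \eqref{dt} for every $f\in\cZ$.

Let $u$ be a regular solution and $f(t)=e^{-t\cL}u(t)$. Then
$f\in C^1(\R;\cH)$, with $f'=e^{-t\cL}Q(u)$. The expression
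$d\sigma_t(f)[g]$ is jointly continuous on $\R\times\cH\times\cH$.
Therefore
$$\sigma_{t+h}(f(t+h))-\sigma_{t+h}(f(t))
=h\,e^{-t\cL}d\sigma(u(t))[Q(u(t))]+o(h).$$
By \eqref{dt}, the difference $\sigma_{t+h}(f(t))-\sigma_t(f(t))$ has the
opposite leading term. So $\sigma_t(f(t))=e^{-t\cL}\sigma(u(t))$ has
derivative zero.
\end{proof}

\section{The proof of the limit \eqref{lim}}

For large $|t|$, the components of a free wave are ordered in $y$ according
to their velocity $\nu:=-\partial_\eta\omega=-6\eta/\xi$. We regard
functions of $\nu$ as Fourier multipliers.

\begin{lem}\label{free}
{\rm(a)} For every interval $J$, the operators $e^{-t\cL}1_J(y/t)e^{t\cL}$
converge strongly on $\cH_\C$ to $1_J(\nu)$ as $|t|\to\infty$.

{\rm(b)} If $f\in\cD^\infty$, then
$\|e^{t\cL}f\|_{L^\infty}\les_f|t|^{-1}$.
\end{lem}

\begin{proof}
For $\theta\in\R$, the Fourier transform of
$e^{-t\cL}e^{i\theta y/t}e^{t\cL}f$ is
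$$e^{i\theta\nu+3i\theta^2/(t\xi)}\,\hat f(\xi,\eta-\theta/t).$$
Hence these unitary groups converge strongly to $e^{i\theta\nu}$. Since
$\nu$ has no eigenvalues, the spectral projections of intervals converge
strongly as well. This proves (a).

For (b), choose $\chi\in C_c^\infty(\R\setminus\{0\})$ with
$\chi(\xi)\hat f=\hat f$. In the convolution kernel of $\chi(D)e^{t\cL}$,
the integral in $\eta$ is Gaussian. It leaves $|t|^{-1/2}$ times an
integral in $\xi$ with a smooth compactly supported amplitude and the phase
$t\xi^3+\xi(x-y^2/(12t))$. Van der Corput's lemma gives a second factor
$|t|^{-1/2}$. Since $f\in L^1$, (b) follows.
\end{proof}

\begin{proof}[Proof of \eqref{lim}]
The maps $\sigma_t$ are Lipschitz on bounded sets, uniformly in $t$. We may
therefore assume $f\in\cD^\infty$. We treat $t\to+\infty$; for
$t\to-\infty$ the order of the products below is reversed.

Choose $\rho$ with $|\nu|<\rho$ on the support of $\hat f$, and cut
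$[-\rho,\rho)$ into equal intervals $J_1<\dots<J_n$. Put
$$v=e^{t\cL}f,\qquad v_j=1_{J_j}(y/t)\,v\in\cD,\qquad f_j=1_{J_j}(\nu)f .$$
By Lemma \ref{free}(a), $e^{-t\cL}v_j\to f_j$ and $\|v-\sum_jv_j\|\to0$.
Hence
\begin{equation}\label{prod}
\cS(v)=\cS(v_n)\cdots\cS(v_1)+o(1)\quad\text{in }\HS .
\end{equation}
By Lemma \ref{free}(b), $\|v_j\|_{L^1_yL^\infty_x}\les_f1/n$ uniformly in
$t$. From the identity
$$\cS(v_j)-1+iT_1v_j
=-i\int V_{v_j}(y)\big(\cS(v_j1_{(-\infty,y)})-1\big)\,dy$$
we deduce
$$\sum_j\|\cS(v_j)-1+iT_1v_j\|_{\HS}
\les_f\frac1n\sum_j\|v_j\|\les_fn^{-1/2}.$$

The operators $\cS(v_j)$ are unitary. The operators $T_1v_j$ are
self-adjoint, so
$$\prod_j\|1-iT_1v_j\|_{\op}\le\prod_j(1+\|v_j\|^2)^{1/2}
\le e^{\|f\|^2/2}.$$
We can thus replace the factors in \eqref{prod} by $1-iT_1v_j$, one at a
time, with a total error $O_f(n^{-1/2})$. Using \eqref{iso}, we obtain
$$\limsup_{t\to+\infty}\big\|e^{-4itD^3}\cS(v)e^{4itD^3}
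-(1-iT_1f_n)\cdots(1-iT_1f_1)\big\|_{\HS}\les_fn^{-1/2}.$$
The first operator is $1-iT_1\sigma_t(f)$, and the product does not depend
on $t$. Since $n$ is arbitrary, $\sigma_t(f)$ is Cauchy as $t\to+\infty$.
\end{proof}

\section{The proof of the estimate \eqref{stab}}

For $u,v,w\in\cD$ define
\begin{align*}
M(u,v)w&:=\int\Psi_u(\infty,y)V_w(y)\Psi_v(y,-\infty)\,dy\\
&\phantom{:}=\sum_{a,b\ge0}(-i)^{a+b}\,
T_{a+b+1}(\underbrace{u,\dots,u}_a,w,\underbrace{v,\dots,v}_b).
\end{align*}
Apply \eqref{multi} with $m=m_u+m_v+m_w$ and $\|w\|=1$. It shows that
$M(u,v)$ extends to a bounded linear map $\cH_\C\to\HS$, which is an entire
function of $(u,v)\in\cH_\C^2$. This function is bounded and Lipschitz on
bounded sets, and $M(0,0)=T_1$. Integrating the $y$-derivative of
$\Psi_u(\infty,y)\Psi_v(y,-\infty)$, we find
\begin{equation}\label{Mdiff}
T_1(\sigma(u)-\sigma(v))=M(u,v)(u-v).
\end{equation}

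We need two lemmas. The first says that high frequency inputs which are
disjoint in $y$ give almost orthogonal outputs, even when $u$ and $v$ are
large.

\begin{lem}\label{orth}
Let $u,v\in\cH$ have norm at most $R$ and frequency support in
$|\xi|\le N_0$. Let $w_\pm\in\cH_\C$ have frequency support in $|\xi|\ge N$
and be supported in $\pm(y-y_0)\ge0$, for some $y_0\in\R$. Then
$$\big|\langle M(u,v)w_+,M(u,v)w_-\rangle_{\HS}\big|
\les_R2^{-N/N_0}\,\|w_+\|\,\|w_-\| .$$
\end{lem}

\begin{proof}
By approximation we may assume that all four functions are in $\cD$. For
$\lambda\in\C$ set
\begin{align*}
G^\pm(\lambda)&:=\Psi_{\lambda u}(y_0,\infty)\,
\big(M(\lambda u,\lambda v)w_\pm\big)\,\Psi_{\lambda v}(-\infty,y_0)\\
&\phantom{:}=\int\Psi_{\lambda u}(y_0,y)\,V_{w_\pm}(y)\,
\Psi_{\lambda v}(y,y_0)\,dy .
\end{align*}
At $\lambda=1$ the two outer factors in the first line are unitary. So the
inner product to be estimated equals $\langle G^+(1),G^-(1)\rangle_{\HS}$.

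Since $\Psi_{\lambda u}(y',y)=\Psi_{\bar\lambda u}(y,y')^*$, and likewise
for $v$, the first line shows that $G^\pm$ is entire and that
$\|G^\pm(\lambda)\|_{\HS}\les_R\|w_\pm\|$ for $|\lambda|\le2$. Its Taylor
coefficients therefore satisfy
\begin{equation}\label{tail}
\|G^\pm_n\|_{\HS}\les_R2^{-n}\|w_\pm\| .
\end{equation}

Now expand the two propagators in the second line, and use \eqref{VW} and
\eqref{weyl}. We find $G_n^\pm=\Op(g_n^\pm)$, where $g_n^\pm$ is bounded,
compactly supported, and carried by the points
$$z'=(\xi',s')=(\xi,y\xi)+\sum_{j=1}^n(\xi_j,y_j\xi_j).$$
Here $|\xi|\ge N$, $|\xi_j|\le N_0$, $\pm(y-y_0)>0$, and every $y_j$ lies
between $y_0$ and $y$. Suppose that $nN_0<N$. Then $\xi'$ has the sign of
$\xi$, and
$$s'-y_0\xi'=\xi(y-y_0)+\sum_{j=1}^n\xi_j(y_j-y_0)$$
has the sign of $\xi(y-y_0)$. Hence $\pm(y(z')-y_0)>0$. By \eqref{weyl},
$G_n^+$ and $G_{n'}^-$ are orthogonal whenever $n,n'<N/N_0$. The remaining
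terms are bounded by \eqref{tail}.
\end{proof}

\begin{lem}\label{coer}
For every $R$ there is $N$ such that, if $u,v\in\cY$ have norm at most $R$,
then
\begin{equation}\label{coerc}
\|w\|\les_R\|M(u,v)w\|_{\HS}+\|P_{\le N}w\|\qquad
\text{for all }w\in\cH_\C .
\end{equation}
\end{lem}

\begin{proof}
Since $M(u,v)$ is bounded, it suffices to prove that
$\|M(u,v)w\|_{\HS}\ge\frac14\|w\|$ when $w=P_{>N}w$. We have
$\|P_{>N_0}u\|,\|P_{>N_0}v\|\le RN_0^{-1/2}$. Choose $N_0=N_0(R)$ so that
replacing $u,v$ by $P_{\le N_0}u,P_{\le N_0}v$ changes $M(u,v)$ by at most
$1/4$ in norm. It remains to prove the lower bound $\frac12\|w\|$ when $u$
and $v$ have frequency support in $|\xi|\le N_0$.

Cut $\R$ into $n\les1+R^2$ intervals $I_j$, on each of which
$\int(m_u+m_v)$ is so small that $\|M(u1_{I_j},v1_{I_j})-T_1\|\le1/4$. Put
$w_j=w1_{I_j}$. By the group law, $M(u,v)w_j$ is obtained from
$M(u1_{I_j},v1_{I_j})w_j$ by multiplying on the left and on the right by
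unitary operators. Thus $\|M(u,v)w_j\|_{\HS}\ge\frac34\|w_j\|$. Lemma
\ref{orth} applies to all the cross terms, and gives
$$\|M(u,v)w\|_{\HS}^2\ge
\Big(\frac9{16}-C_R\,n\,2^{-N/N_0}\Big)\|w\|^2 .$$
For $N=N(R)$ large, this is at least $\frac14\|w\|^2$.
\end{proof}

\begin{proof}[Proof of \eqref{stab}]
Put $w=u-v$ and $g=\sigma(u)-\sigma(v)$, and take $N$ from Lemma
\ref{coer}.

\smallskip
\noindent\textbf{Step 1.} Estimate in $\cH$.

By \eqref{Mdiff}, the boundedness of $M$, and \eqref{coerc},
$$\|g\|\les_R\|w\|,\qquad\|w\|\les_R\|g\|+\|P_{\le N}w\| .$$

\noindent\textbf{Step 2.} Estimate in $L^2$.

The map $\sigma$ commutes with $\tau_h$. So \eqref{Mdiff} gives
$$T_1\Delta_hg=M(u,v)\Delta_hw
+\big(M(\tau_hu,\tau_hv)-M(u,v)\big)\tau_hw .$$
The last term has norm $\les_R(\|\Delta_hu\|+\|\Delta_hv\|)\|w\|$. By
\eqref{diff}, its norm in $L^2(dh/h^2)$ is $\les_R\|w\|$. Using the
boundedness of $M(u,v)$ and \eqref{diff} again, we obtain
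$$\|g\|_{L^2}\les_R\|w\|_{L^2}+\|w\| .$$
Applying \eqref{coerc} to $\Delta_hw$ instead, we obtain
$$\|w\|_{L^2}\les_R\|g\|_{L^2}+\|w\|+\|P_{\le N}w\|_{L^2}
\les_R\|g\|_{L^2}+\|w\| .$$
Together with Step 1, these two bounds prove \eqref{stab}. This completes
the proof of Proposition \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} I. Bejenaru, \emph{The almost optimal multilinear restriction
estimate for hypersurfaces with curvature: the case of $n-1$ hypersurfaces
in $\R^n$}, Int. Math. Res. Not. (2022); arXiv:2002.12488.

\bibitem{BBC} I. Bejenaru, V. Borges and T. Chan, \emph{Transference theory
for the trilinear restriction estimate and an application to the quadratic
NLS in 3D}, arXiv:2610.22237.

\bibitem{BD} I. Bejenaru and D. De Silva, \emph{Low regularity solutions
for a 2D quadratic non-linear Schr\"odinger equation}, Trans. Amer. Math.
Soc. 360 (2008); arXiv:math/0609241.

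\bibitem{BT} I. Bejenaru and T. Tao, \emph{Sharp well-posedness and
ill-posedness results for a quadratic non-linear Schr\"odinger equation},
J. Funct. Anal. 233 (2006).

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear
restriction and Kakeya conjectures}, Acta Math. 196 (2006).

\bibitem{Br} R. M. Brown, \emph{Estimates for the scattering map associated
with a two-dimensional first-order system}, J. Nonlinear Sci. 11 (2001).

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated
to filtrations}, J. Funct. Anal. 179 (2001).

\bibitem{CIKS} J. Colliander, A. D. Ionescu, C. E. Kenig and G. Staffilani,
\emph{Weighted low-regularity solutions of the KP-I initial-value problem},
Discrete Contin. Dyn. Syst. 20 (2008).

\bibitem{Dr} V. S. Dryuma, \emph{Analytic solution of the two-dimensional
Korteweg--de Vries equation}, JETP Lett. 19 (1974).

\bibitem{FA} A. S. Fokas and M. J. Ablowitz, \emph{On the inverse
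scattering of the time-dependent Schr\"odinger equation and the associated
Kadomtsev--Petviashvili (I) equation}, Stud. Appl. Math. 69 (1983).

\bibitem{Fo} G. B. Folland, \emph{Harmonic Analysis in Phase Space},
Princeton University Press, 1989.

\bibitem{FLLS} R. L. Frank, M. Lewin, E. H. Lieb and R. Seiringer,
\emph{Strichartz inequality for orthonormal functions}, J. Eur. Math. Soc.
16 (2014).

\bibitem{Gu} Z. Guo, \emph{Remark on the low regularity well-posedness of
the KP-I equation}, preprint (2024).

\bibitem{GM} Z. Guo and L. Molinet, \emph{On the well-posedness of the KP-I
equation}, preprint (2024).

\bibitem{GPW} Z. Guo, L. Peng and B. Wang, \emph{On the local regularity of
the KP-I equation in anisotropic Sobolev space}, J. Math. Pures Appl. 94
(2010).

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, \emph{Well-posedness and
scattering for the KP-II equation in a critical space}, Ann. Inst. H.
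Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{HIT} B. Harrop-Griffiths, M. Ifrim and D. Tataru, \emph{The
lifespan of small data solutions to the KP-I}, Int. Math. Res. Not. (2017).

\bibitem{HN} N. Hayashi and P. I. Naumkin, \emph{Large time asymptotics for
the Kadomtsev--Petviashvili equation}, Comm. Math. Phys. 332 (2014).

\bibitem{IKT} A. D. Ionescu, C. E. Kenig and D. Tataru, \emph{Global
well-posedness of the KP-I initial-value problem in the energy space},
Invent. Math. 173 (2008).

\bibitem{IO} T. Iwabuchi and T. Ogawa, \emph{Ill-posedness for the
nonlinear Schr\"odinger equation with quadratic non-linearity in low
dimensions}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{Ke} C. E. Kenig, \emph{On the local and global well-posedness
theory for the KP-I equation}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire 21 (2004).

\bibitem{KT} H. Koch and N. Tzvetkov, \emph{On finite energy solutions of
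the KP-I equation}, Math. Z. 258 (2008).

\bibitem{Ly} T. J. Lyons, \emph{Differential equations driven by rough
signals}, Rev. Mat. Iberoam. 14 (1998).

\bibitem{Ma} S. V. Manakov, \emph{The inverse scattering transform for the
time-dependent Schr\"odinger equation and Kadomtsev--Petviashvili
equation}, Physica D 3 (1981).

\bibitem{MST1} L. Molinet, J.-C. Saut and N. Tzvetkov, \emph{Well-posedness
and ill-posedness results for the Kadomtsev--Petviashvili-I equation}, Duke
Math. J. 115 (2002).

\bibitem{MST2} L. Molinet, J.-C. Saut and N. Tzvetkov, \emph{Global
well-posedness for the KP-I equation}, Math. Ann. 324 (2002).

\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, \emph{A nonlinear
Plancherel theorem with applications to global well-posedness for the
defocusing Davey--Stewartson equation and to the inverse boundary value
problem of Calder\'on}, Invent. Math. 220 (2020).

\bibitem{OT} T. Ozawa and Y. Tsutsumi, \emph{Space-time estimates for null
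gauge forms and nonlinear Schr\"odinger equations}, Differential Integral
Equations 11 (1998).

\bibitem{Zh} X. Zhou, \emph{Inverse scattering transform for the time
dependent Schr\"odinger equation with applications to the KPI equation},
Comm. Math. Phys. 128 (1990).

\end{thebibliography}

\end{document}
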